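# Classification of $\mathcal P(\Phi)_3$ theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the continuum limits of $O(n)$-invariant nearest-neighbour lattice fields on the three-dimensional torus. The single-site measure is arbitrary and may depend on the cutoff in any way. We assume only that the field strength is renormalized by at most a fixed small fraction, in the sense that the high Fourier modes nearly saturate the infrared bound. We prove that every limit is a constant multiple of a $\Phi^4_3$ field or of a massive free field. In this class, therefore, no choice of counterterms produces a $\Phi^6_3$ measure or one of higher degree. The same classification holds for the classical limits of lattice Bose gases with $p$-body interactions. The proof is a renormalization group argument without cluster expansions: reflection positivity forces a small effective interaction to be local, to any polynomial precision.

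## 1. Introduction

Let $\Lambda=\mathbb R^3/\mathbb Z^3$ and let $\mathcal P$ be a radial polynomial of degree $2p$ on $\mathbb R^n$. The $\mathcal P(\Phi)_3$ measure is formally

$$
\mathcal Z^{-1}\exp\Big(-\int_\Lambda \big(\tfrac12|\nabla u|^2+\mathcal P(u)+\text{counterterms}\big)\Big)\,\mathcal Du. \tag{1.1}
$$

For $p=2$ it was constructed in [GJ73, FO76]; see also [BFS83, GH21]. By power counting, the interaction is marginal for $p=3$ and non-renormalizable for $p\ge4$.

Such measures describe Bose gases in the classical-field limit [LNR15, LNR21, FKSS22]. The $\Phi^4_2$ and $\Phi^4_3$ measures were obtained in this way in [FKSS25, NZZ25, Lia26b]. Nam, Yang and Zhu [NYZ26] derived every defocusing radial $\mathcal P(\Phi)_2$ measure from $p$-body interactions, and raised the question of higher-order local measures in three dimensions. Nonlocal three-body interactions are treated in [Lia26a].

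We answer this question for the nearest-neighbour lattice regularization. We allow any cutoff-dependent potential, polynomial or not, and assume that the two-point function at high momenta is within a fixed small factor of the free one. Our main result is that

$$
\text{every continuum limit is a multiple of a }\Phi^4_3\text{ field or of a massive free field.}
$$

Thus the infinite family of two-dimensional theories reduces to two parameters and a normalization.

Triviality at arbitrary coupling is known in dimensions $d\ge4$ [Aiz82, Frö82, ADC21]. Those proofs use correlation inequalities that are not available for general potentials. Rigorous renormalization group methods follow specified weakly coupled potentials [GK85a]. The closest such result is by Bauerschmidt, Lohmann and Slade [BLS20], who construct the tricritical point of the $|\varphi|^6$ model on $\mathbb Z^3$ and prove that its two-point function decays like $|x|^{-1}$. Weak universality theorems [HX18, FG19, LTW23] give quartic limits for higher-order nonlinearities that vanish like a power of the cutoff length, which excludes the marginal regime. In the axiomatic setting, Baumann [Bau87] constrained irreducible fields with canonical commutation relations, but in three space-time dimensions his constraints allow a sextic interaction. We know of no earlier classification of the limits.

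There are three difficulties.

First, nothing is known about the potential at large fields, so the usual expansions that prove locality of the effective interaction do not apply. We show that locality follows from smallness. If partition functions on a bounded family of small tori are close to Gaussian ones, the transfer operators are nearly of rank one, and this property improves as the tori grow. For homogeneous models, a doubling argument of this kind underlies the recent work on the Haldane gap; see [Gro26, Lu26]. Our version allows inhomogeneous sources and can be repeated at every scale.

Second, a small torus could be dominated by a phase that plays no role in the actual volume. We exclude this with multiscale cutoffs and a chessboard estimate with unequal exponents.

Third, the effective sextic coupling may be negative. It would then grow with the length scale and could survive in the limit, as in [GK85b]. We rule this out by running the flow around a nonzero constant field and comparing free energies.

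## 2. Setting and main result

Fix $n\ge1$. Let $N$ run through a sequence of powers of two, and put $\Lambda_N=(\mathbb Z/N\mathbb Z)^3$. Let $\rho_N$ be any $O(n)$-invariant positive measure on $\mathbb R^n$ for which

$$
d\nu_N(\phi)=\mathcal Z_N^{-1}e^{-\frac12\|\nabla\phi\|_2^2}\prod_{x\in\Lambda_N}\rho_N(d\phi_x) \tag{2.1}
$$

is a probability measure. The norm is a sum over nearest-neighbour edges. We identify $\nu_N$ with the law of the distribution $u=N^{-5/2}\sum_x\phi_x\delta_{x/N}$ on $\Lambda$. Every discretization of (1.1) with the nearest-neighbour gradient and on-site counterterms has this form.

Put $\omega_N(k)=4N^2\sum_i\sin^2(\pi k_i/N)$. The infrared bound [FSS76] states that

$$
\mathcal E_N(k):=n^{-1}\omega_N(k)\,\mathbb E|\hat u(k)|^2\le1,\qquad 0\ne k\in(\mathbb Z/N\mathbb Z)^3.
$$

**Assumption 2.1** (with parameter $\eta>0$). There is $k_0$ such that, for all $N$ and $k_0\le M\le N/2$, the average of $\mathcal E_N(k)$ over $0<|k|_\infty\le M$ is at least $1-\eta$.

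This says that the high modes carry nearly their equipartition share of kinetic energy. It involves only the two-point function. Some condition of this kind is needed, since a mass of order $N$ gives the limit $u=0$. The assumption holds for every $\eta$ if $u$ can be coupled to a lattice free field of fixed mass so that the difference has bounded mean square in the discrete $L^2(\Lambda)$ norm.

The standard approximations $\nu_N^{g,m}$ of $\Phi^4_3$ are given by

$$
\rho_N(ds)=\exp\big(-gN^{-1}|s|^4-(m-a_N(g))N^{-2}|s|^2\big)\,ds. \tag{2.2}
$$

We use the following result of [GH21, Theorem 1.1, Remark 1.2 and Section 4]. For $g>0$ there are constants $a_N(g)=O(N)$ such that, for every $m\in\mathbb R$, the sequence $\nu_N^{g,m}$ is tight and has the coupling just described. A *$\Phi^4_3$ measure* is a limit point of such a sequence. For $g=0$ we take $a_N=0$ and $m>0$, which gives the massive free field.

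**Theorem 2.2.** *For each $n\ge1$ there is $\eta_n>0$ with the following property. Suppose that $(\nu_N)$ satisfies Assumption 2.1 with $\eta\le\eta_n$ and converges weakly to a measure $\nu$ on $\mathcal D'(\Lambda;\mathbb R^n)$. Then $\nu$ is the law of $\sqrt{Z_\infty}\,\Phi$, where $1-\eta\le Z_\infty\le1$ and $\Phi$ is a $\Phi^4_3$ field or a massive free field.*

The constant $\eta_n$ does not depend on the potentials or on their degree. The bare couplings are not assumed to tend to zero.

We turn to Bose gases. On the bosonic Fock space over $\ell^2(\Lambda_N)$ put $\psi_x=\sqrt\lambda\,a_x$, where $\lambda=\lambda_N$, and let

$$
\mathbb H=\sum_{\langle xy\rangle}(\psi_x-\psi_y)^*(\psi_x-\psi_y)+\sum_x\sum_{l=1}^pb_{l,N}(\psi_x^*)^l\psi_x^l,\qquad \Gamma=e^{-\mathbb H}/\operatorname{Tr}e^{-\mathbb H}.
$$

Let $\mu_N$ be the lower symbol (Husimi measure) of $\Gamma$ at scale $\lambda$. It is a probability measure on fields $\psi:\Lambda_N\to\mathbb C$, and we set $\phi=\sqrt2(\operatorname{Re}\psi,\operatorname{Im}\psi)$. Let $\hat a_k$ annihilate the normalized plane wave of momentum $k$.

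**Theorem 2.3.** *For $p\ge2$ and $a>0$ there is $C(p,a)$ such that the following holds. Let $|b_{l,N}|\le N^a$, $b_{p,N}\ge N^{-a}$ and $\lambda\le N^{-C(p,a)}$. Suppose that Assumption 2.1 holds with $\eta=\eta_2/2$ for*

$$
\mathcal E_N(k)=\lambda N^{-2}\omega_N(k)\operatorname{Tr}(\hat a_k^*\hat a_k\Gamma).
$$

*Then every weak limit of $\mu_N$ is as in Theorem 2.2, with $n=2$.*

### Strategy of the proof of Theorem 2.2

**Locality.** At scale $\ell$ we give a mass to the block averages of $\phi$, and define an effective interaction $V$ through partition functions with a source. If $V$ has size $\delta$ on tori with about $\log^2(1/\delta)$ blocks per side, then on much larger tori it is a sum of local terms, up to an error $\delta^{100}$.

**The flow.** Each step multiplies $\ell$ by a tiny power of $1/\delta$. It takes place on tori where the total interaction is small, so Taylor's formula is enough. The sextic coupling cannot be appreciably negative, and it decreases when it is positive. Assumption 2.1 starts the flow and keeps the quadratic and quartic couplings small until $\ell$ is comparable to $N$.

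**Identification of the limit.** Two numbers survive as $N\to\infty$. We match them with $g$ and $m$ in (2.2). The two effective interactions then differ by $o((\ell/N)^3)$ per block, which forces the limits to agree.

The proof relies on reflection positivity. It does not cover Bose gases in continuous space, or limits with a large field-strength renormalization.

### Organization of the paper

Section 3 defines the effective interaction, and Section 4 proves its locality. Section 5 analyses one renormalization step. Section 6 derives the consequences of Assumption 2.1. Theorems 2.2 and 2.3 are proved in Sections 7 and 8. Appendix A contains elementary lattice estimates.

### Notations

We fix, in this order, a small constant $c_1$, a large constant $C_1$, a small constant $\epsilon_0$ and a large power of two $J$. Unless stated otherwise, $C$ and $c$ depend only on $n$ and on constants fixed earlier. The parameter $\delta>0$ is always below a threshold depending on these constants. We set

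$$
K=\log(1/\delta),\qquad H=C_1K,\qquad r=\min\{J^j:J^j\ge K^2\},\qquad\kappa=10^{-6}.
$$

An error is *negligible* if it is $O(\delta^{50})$. We write $\tau_xh=h(x+\cdot)$.

## 3. Block spins and the effective interaction

In Sections 3–6 we allow a factor $\sigma_0$, with $|\sigma_0-1|\le\epsilon_0$, in front of $\|\nabla\phi\|_2^2$ in (2.1). This is a rescaling of the field, and Assumption 2.1 then refers to $\sqrt{\sigma_0}\phi$. Put $f=N^{-3}\log\mathcal Z_N$. We always assume that $\hat u(0)$ is tight.

### 3.1. Norms and Gaussian fields

Let $\ell$ be a power of two. A *block* is a closed cube $B=\ell j+[0,\ell]^3$ with $j\in\mathbb Z^3$. For a site or edge of $B$, let $\chi_B$ be the reciprocal of the number of blocks containing it. The notations $(\cdot,\cdot)_B$ and $\|\cdot\|_B$ refer to sums with these weights. Set

$$
Q_B\phi=\ell^{-5/2}\sum_x\chi_B(x)\phi_x,\qquad A=-\sigma\Delta+Q^*Q,\qquad\sigma\in[\tfrac12,2].
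$$

We use tori $\mathbb T$ with $M_1\times M_2\times M_3$ blocks, where each $M_i$ is a power of two, and write $|\mathbb T|=M_1M_2M_3$. The cubic torus with $M$ blocks per side is $\mathbb T_M$. The family $\mathfrak T(t)$ consists of the tori with $2t\le M_i\le4Jt$.

Let $[g]_B$ be the infimum of $\sum_j|a_j|$ over all representations $g=\sum_ja_j1_{Y_j}$ on $B$, where the $Y_j$ are products of intervals. For a union $X$ of blocks, put

$$
\|h\|_{\ell,X}=\max_{B\subset X}\Big(\ell^{1/2}\max_B|h|+\ell^{3/2}\sum_i[\nabla_ih]_B\Big).
$$

We omit $X$ when it is the whole torus. This norm tolerates the kinks created by reflections.

**Lemma 3.1.**

(i) *Extension by reflection in block faces preserves the norm. Moreover, $\|\tau_xh\|_\ell\le C\|h\|_\ell$ and $\|h\cdot k\|_{\ell,X}\le C\ell^{-1/2}\|h\|_{\ell,X}\|k\|_{\ell,X}$.*

(ii) *Let $\|h\|_{L\ell}\le1$, and let $X$ be a cube centred at $0$ of side $a\ell\le L\ell$. Put $k_x=\tau_xh-h_x$ and $k_x^{\rm lin}(y)=y\cdot\nabla h(x)$. Then*

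$$
\|h\|_\ell\le L^{-1/2},\qquad\|k_x\|_{\ell,X}\le CaL^{-3/2},\qquad\operatorname{av}_x\|k_x-k^{\rm lin}_x\|_{\ell,X}\le Ca^2L^{-5/2}.
$$

*The average is over a grid of spacing at most $a\ell$ in a block of side $L\ell$.*

(iii) *If $B\subset X$ are cubes of sides $\ell$ and $L\ell$, then $\ell^{1/2}(\operatorname{av}_B\phi-\operatorname{av}_X\phi)=(\mathbf v,\nabla\phi)$, where $\mathbf v$ is supported in $X$, $\|\mathbf v\|_2\le C$ and $\|\mathbf v\|_1\le CL\ell^{3/2}$. The averages use the weights $\chi$.*

**Lemma 3.2.** *On every torus, and in* (i) *and* (ii) *also on $\mathbb Z^3$:*

(i) $|A^{-1}(x,y)|\le C(1+|x-y|)^{-1}e^{-c|x-y|/\ell}$.

(ii) $\|A^{-1}Q^*y\|_{\ell,B}\le C\sum_{B'}e^{-c\operatorname{dist}(B,B')/\ell}|y_{B'}|$.

(iii) *$|\mathbb T|^{-1}\log\det A$ is independent of $\mathbb T$, up to $O(e^{-c\min M_i})$.*

Both lemmas are proved in Appendix A. Covariances of this type are used in Bałaban's block-spin method; see [Dim13].

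A subscript $+$ refers to the scale $\ell_+=L\ell$. Let $\xi$ be the Gaussian field with covariance $A_+^{-1}-A^{-1}$. On $\mathbb Z^3$, let $\varphi$ have covariance $\mathsf C=(-\sigma\Delta)^{-1}-A^{-1}$. Then $\varphi=\xi+\varphi_+$ with independent summands.

In both cases the covariance is $A'^{-1}-A^{-1}$, where $A=A'+Q^*DQ$ and $\frac12\le D\le1$. It therefore equals

$$
A^{-1}Q^*\big(D+DQA'^{-1}Q^*D\big)QA^{-1}. \tag{3.1}
$$

So each field has the form $A^{-1}Q^*y$, where the $y_B$ have bounded variances and covariance matrix at least $\frac12$. By Lemma 3.2, its norm on a block has uniformly Gaussian tails.

Expectations of non-polynomial functions of these fields will be conditioned on the norm being at most $H/8$ in the relevant region. Changing that region has a negligible effect. By (3.1) and the method of images, so does replacing a torus with at least $r/J$ large blocks per side by $\mathbb Z^3$, for a function of $K^C$ blocks.

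### 3.2. Reflection positivity

Gaussian domination [FSS76] states that, for every $\mathbb R^n$-valued function $\mathbf u$ on the edges,

$$
\mathbb E_{\nu_N}e^{(\mathbf u,\nabla\phi)}\le e^{\|\mathbf u\|_2^2/(2\sigma_0)}. \tag{3.2}
$$

Let $F\ge0$ depend on the spins in one block, and let $\mathbf q=(q_1,q_2,q_3)$ consist of even integers. Repeat $F$ by reflections over a torus of $q_1\times q_2\times q_3$ blocks, and integrate the product against $\prod\rho_N(d\phi_x)$. Denote the $(q_1q_2q_3)$-th root of the result by $\|F\|_{\mathbf q}$. The following is a variant of the chessboard estimate [FILS78].

**Lemma 3.3.** *The quantity $\|F\|_{\mathbf q}$ is nonincreasing in each $q_i$. Give each layer of blocks perpendicular to direction $i$ an even exponent, so that for each $i$ the reciprocals sum to at least one. If $\mathbf q(B)$ lists the exponents of the three layers containing $B$, then*

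$$
\int\prod_BF_B\prod_x\rho_N(d\phi_x)\le\prod_B\|F_B\|_{\mathbf q(B)}.
$$

*Proof.* Integrating over the interior spins of a layer gives a kernel $T$ between its two bounding planes. The reflected layer gives $T^*$, and the full integral is the trace of a product of such operators. Apply Hölder's inequality for Schatten norms. Each $\|T\|_q^q=\operatorname{Tr}(TT^*)^{q/2}$ is an integral of the same kind on a torus with $q$ layers, so the argument can be repeated in the other two directions. The monotonicity is that of Schatten norms. ∎

### 3.3. Stages

A *stage* consists of parameters $\ell,\delta,\sigma$, a *centre* $h_0\in\mathbb R^n$, and an event $G$. The event depends on $\nabla\phi$ in one block and is invariant under $O(n)$ and the symmetries of the cube. A block is *good* if its copy $G_B$ of $G$ holds, and *bad* otherwise. Define

$$
F_B(\phi,h)=1_{G_B}1_{\{|Q_B(\phi-h_0)|\le H^2\}}\exp\Big(-\tfrac{\sigma_0}2\|\nabla\phi\|_B^2+\sigma(\nabla h,\nabla\phi)_B-\tfrac\sigma2\|\nabla h\|_B^2-\tfrac12|Q_B(\phi-h)|^2\Big).
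$$

Let $E$ be the event that all the indicators equal one, and put

$$
Z(\mathbb T,h)=\int\prod_BF_B\prod_x\rho_N(d\phi_x)=\int1_E\,e^{\frac{\sigma-\sigma_0}2\|\nabla\phi\|_2^2-\frac12(\phi-h,A(\phi-h))}\prod_x\rho_N(d\phi_x). \tag{3.3}
$$

The *effective interaction* is $V=-\log(Z/Z^0)$, where $Z^0(\mathbb T)=\int e^{-\frac12(\phi,A\phi)}d\phi$. For a functional $W(\mathbb T,h)$ we use the seminorm

$$
\|W\|=\inf_{a\in\mathbb R}\,\sup\big\{\,\big|W(\mathbb T,h)-a|\mathbb T|\big|:\ \mathbb T\in\mathfrak T(r),\ \|h-h_0\|_\ell\le H\big\}.
$$

A stage is *admissible* if the following three conditions hold.

**(A1)** $|\sigma-1|\le\epsilon_0$, $2r\ell\le N$ and $\|V\|\le\delta$.

**(A2)** There is a positive measure $\mathfrak m$ on edge functions supported in the block such that

$$
1_{G^c}\le\int e^{(\mathbf u,\nabla\phi)}\,\mathfrak m(d\mathbf u),\qquad\int e^{4\|\mathbf u\|_2^2+2H\ell^{-3/2}\|\mathbf u\|_1}\,\mathfrak m(d\mathbf u)\le e^{-c_1K^2}.
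$$

**(A3)** $\mathfrak p:=(2r)^{-3}\log Z(\mathbb T_{2r},h_0)\ge\ell^3f-K$.

For $h_0=0$, condition (A3) follows from the others when $\ell\le\theta_0N$, where $\theta_0>0$ depends on the sequence $(\nu_N)$. Indeed, (3.2), (A2) and the tightness of $\hat u(0)$ give $\nu_N(G_B\cap\{|Q_B\phi|\le C\})\ge\frac12$. Lemma 3.3, with all exponents $N/\ell$ and $F_B$ inserted in a single block, then yields

$$
\mathfrak p\ge\ell^3f-C_2, \tag{3.4}
$$

where $C_2$ depends only on $n$.

## 4. Locality of the effective interaction

For nonzero Hilbert–Schmidt operators define

$$
\pi(T)=\log\frac{\|T\|_2^4}{\|T\|_4^4},\qquad\mu(T,T')=\log\frac{\|T\|_2\|T'\|_2}{\|TT'\|_2}.
$$

Both are nonnegative, and $\pi(T)=0$ exactly when $T$ has rank one.

**Lemma 4.1.** *Let $T_1,\dots,T_m$ have nonnegative kernels, with $2\le m\le4J$, and let $\epsilon$ be small in terms of $J$. Suppose that $\pi(T_j)\le\epsilon$ for all $j$, and that $\mu(T_j,T_{j+1})\le\frac1{10}\log\frac1\epsilon$ for $j<m$. Then $\pi(T_1\cdots T_m)\le\epsilon^{m/2}$. If the bound on $\mu$ also holds for $j=m$, with $T_{m+1}=T_1$, then*

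$$
\Big|\log\operatorname{Tr}(T_1\cdots T_m)-\sum_{j=1}^m\big(\log\|T_jT_{j+1}\|_2-\log\|T_j\|_2\big)\Big|\le\epsilon^{1/5}. \tag{4.1}
$$

*Proof.* Normalize $\|T_j\|_2=1$. The largest singular value then satisfies $s_1^2\ge e^{-\epsilon}$. Hence $T_j=|a_j\rangle\langle b_j|+E_j$, with nonnegative unit vectors $a_j,b_j$ and $\|E_j\|_2\le\sqrt{2\epsilon}$. The overlaps satisfy

$$
o_j:=\langle b_j,a_{j+1}\rangle=(1+O(\epsilon^{2/5}))\|T_jT_{j+1}\|_2,\qquad\|T_jT_{j+1}\|_2\ge\epsilon^{1/10}.
$$

Expand the product. Each factor $E_j$ removes at most two overlaps, so the trace is $(1+O(\epsilon^{3/10}))\prod_jo_j$. This proves (4.1).

The same expansion gives $\|T\|_2\ge\frac14\epsilon^{m/10}$ for $T=T_1\cdots T_m$. Finally,

$$
1-e^{-\pi(T)}=2\|{\wedge^2}T\|_2^2/\|T\|_2^4,\qquad\|{\wedge^2}T\|_2^2\le\prod_j\|{\wedge^2}T_j\|_2^2\le(\epsilon/2)^m,
$$

which gives the bound on $\pi(T)$. ∎

Divide a torus into cubes with $t$ blocks per side. Let $X$ be a box made of $a_1\times a_2\times a_3$ such cubes, with $a_i\in\{1,2\}$. Reflecting $(X,h|_X)$ in all three directions gives a torus with a field on it, which we denote by $\mathsf D(X,h)$. Define

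$$
\mathcal K_tW(\mathbb T,h)=\tfrac18\sum_X(-1)^{a_1+a_2+a_3}\,W(\mathsf D(X,h)).
$$

This is an inclusion–exclusion formula of Kikuchi type [Kik51]. It is a product of three commuting one-dimensional operations. In each of them the end terms cancel, which gives $\mathcal K_{t'}\mathcal K_t=\mathcal K_t$ for $t'\ge Jt$. We write $\mathcal K=\mathcal K_{Jr}$.

Let $v_\circ$ be the distance, in $\|\cdot\|$, from $V$ to the functionals $\sum_Bw(h|_B)$ with $w$ invariant under reflections. In particular $v_\circ\le\|V\|$.

**Proposition 4.2.** *Assume* (A1). *Let $t$ be a power of $J$ with $Jr\le t\le\delta^{-2}$ and $t^{1.1}v_\circ\le1$. Then*

$$
|V-\mathcal KV|(\mathbb T,h)\le\delta^{100}\qquad\text{for }\mathbb T\in\mathfrak T(t),\ \|h-h_0\|_\ell\le H. \tag{4.2}
$$

*Moreover, whatever the size of $N/\ell$,*

$$
\big|(\ell/N)^3\log Z(\Lambda_N,h_0)-\mathfrak p\big|\le1. \tag{4.3}
$$

*Proof.* A slab carrying a field $h$ defines a transfer operator, as in Lemma 3.3. Let $\pi_t$ and $\mu_t$ be the suprema of $\pi$ and $\mu$ over slabs, or adjacent pairs of slabs, with thickness $t$, transverse sides in $\{2t,4t\}$ and $\|h-h_0\|_\ell\le H$. Both $\pi$ and $\mu$ are linear combinations of values of $\log Z$. Terms proportional to the volume cancel in these combinations, and so do the sums $\sum_Bw(h|_B)$.

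**Step 1: One enlargement.** Suppose that

$$
\pi_t\le\epsilon,\qquad\mu_t\le10^{-5}J^{-2}\log(1/\epsilon). \tag{4.4}
$$

By (4.1), the one-dimensional formula in direction 1 holds with error $\epsilon^{1/5}$ when $2t\le M_1\le4Jt$ and $M_2,M_3\in\{2t,4t\}$.

Apply that formula to each value of $\log Z$ entering $\pi$ and $\mu$ for slabs perpendicular to direction 2. For these slabs, now with $M_1\le4Jt$, we obtain $\pi\le\epsilon^{1/6}$ and $\mu\le4J\mu_t+\epsilon^{1/6}$. So the formula in direction 2 holds with error $\epsilon^{1/30}$.

Repeating this, slabs perpendicular to direction 3 with $M_1,M_2\le4Jt$ satisfy $\pi\le\epsilon^{1/36}$ and $\mu\le16J^2\mu_t+\epsilon^{1/36}$. Lemma 4.1 applies to them and gives

$$
|\log Z-\mathcal K_t\log Z|\le\epsilon^{1/200}\ \text{ on }\mathfrak T(t),\qquad\pi_{Jt}\le\epsilon^{J/72},\qquad\mu_{Jt}\le16J^2\mu_t+\epsilon^{1/200}. \tag{4.5}
$$

For the last bound, expand $\mu$ of two thick slabs by (4.1). All terms cancel except $\mu$ of the two thin slabs at their interface.

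**Step 2: Iteration.** Put $t_j=J^jr$ and $\epsilon_j=\delta^{(J/72)^j/2}$. Take $J$ so large that $\epsilon_1^{1/200}\le\delta^{200}$ and $2304J\le J^{1.1}$.

By (A1) and Lemma 3.2(iii), condition (4.4) holds for $j=0$. The tori defining $\mu_{t_1}$ still belong to $\mathfrak T(r)$, so $\mu_{t_1}\le2v_\circ+\delta^{200}$. Then (4.5) gives, inductively,

$$
\mu_{t_j}\le C(32J^2)^{j-1}(v_\circ+\delta^{200})\le C(J/72)^{j-1}\qquad\text{for }t_j\le t.
$$

Thus (4.4) holds at all these levels.

Let $e_j$ be the supremum of $|\log Z-\mathcal K\log Z|/|\mathbb T|$ on $\mathfrak T(t_j)$. Then $e_1\le\delta^{200}$. Since $\mathcal K_{t_{j+1}}$ uses only tori in $\mathfrak T(t_j)$, we have $e_{j+1}\le27e_j+\delta^{200}$. Together with Lemma 3.2(iii), this proves (4.2).

**Step 3: The constant field.** For $h=h_0$ the slab operators are symmetric, so $\mu=\pi/2$ and the iteration continues for all $j$. The eight tori entering $\mathcal K_{t_j}$ have the same value of $|\mathbb T|^{-1}\log Z$, up to $C\epsilon_j$. By (4.5), this value is constant on $\mathfrak T(t_j)$ up to $C\epsilon_j^{1/200}$. Consecutive families overlap and the errors are summable, which proves (4.3). ∎

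Bounds on values also control derivatives. Call a function $W$ of the field *regular* if, on each line $h+\zeta k$ with $\|k\|_\ell\le1$, it extends analytically to $|\zeta|\le K^{-C}$ with oscillation at most $\delta^{-1}$.

**Lemma 4.3.** *If $W$ is regular on a ball, its derivatives of order at most eight are bounded by $K^C(\sup|W|+\delta^{100})$ at distance one from the boundary. If $\|V\|\le1$, then $V$ is regular on $\mathfrak T(r)$ at distance one from the boundary of its ball, with oscillation at most one.*

*Proof.* On an interval of length $K^{-C}$, the Taylor polynomial of degree $CK$ approximates $W(h+\zeta k)$ and its first eight derivatives to within $\delta^{100}$. Apply Markov's inequality for polynomials, and polarize.

For the second claim, $Z(h+\zeta k)$ is analytic in $\zeta$, and

$$
|Z(h+\zeta k)|\le Z(h+k\operatorname{Re}\zeta)\,e^{|\zeta|^2(k,Ak)/2}\le CZ(h)\qquad\text{for }|\zeta|\le K^{-C}.
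$$

Cauchy's estimate gives $|Z(h+\zeta k)/Z(h)-1|\le\frac12$ on a smaller disc. ∎

The sums, differences and Gaussian averages formed from $V$ below are therefore regular too.

We call the cubes used in $\mathcal K$ *cells*. Sharing the term of each box $X$ equally among its cells, we can write

$$
\mathcal KW(h)=\sum_bU_W(\tau_bh),
$$

where $b$ runs over the centres of the cells. The function $U_W$ depends on 27 cells and has the symmetries of the cube. Up to an additive constant, it is bounded by $C\|W\|$. Define the *effective potential*

$$
\mathcal U_W(s)=(Jr\ell)^{-3}\,\mathbb E\,U_W(s+\varphi),\qquad s\in\mathbb R^n.
$$

Suppose that $W=\sum_BW_B$, where the $W_B$ are covariant under the symmetries of the block grid and depend on the field within distance $2r\ell$ of $B$. Then

$$
\mathcal KW=W,\qquad\mathcal U_W(s)=\ell^{-3}\,\mathbb E\,W_B(s+\varphi). \tag{4.6}
$$

To see this in one direction, note that the neighbourhood of $B$ crosses at most one face of its cell. The two boxes that contain $B$ and end at this face contribute equal terms with opposite signs. The second identity follows because the law of $\varphi$ is invariant under block translations.

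## 5. One renormalization step

Start from an admissible stage. Choose a power $L$ of $J$, a parameter $\delta_+$ and a centre $h_{0,+}$ with

$$
\delta^{-\kappa}\le L\le\delta^{-4\kappa},\qquad\delta^{1.1}\le\delta_+\le\delta^{0.9},\qquad|h_{0,+}-h_0|\le\ell^{-1/2}.
$$

Keep $\sigma$ and put $\ell_+=L\ell$. A new block $B_+$ is declared good if it contains no two disjoint bad blocks, and if

$$
|Q_B\phi-L^{-1/2}Q_{B_+}\phi|\le K\qquad\text{for all }B\subset B_+. \tag{5.1}
$$

Condition (A2) is inherited. For two disjoint bad blocks we multiply the majorants, which contributes at most $L^6e^{-2c_1K^2}$. For a violation of (5.1) we use Lemma 3.1(iii) and $1_{\{Y>a\}}\le e^{t(Y-a)}$, componentwise, with $t=cK$. This contributes at most $CL^3e^{-2c_1K^2}$ if $c_1$ is small. The sum is at most $e^{-c_1K_+^2}$.

### 5.1. Large fields

Let $\mathbb T\in\mathfrak T(t)$, where $t$ is a power of $J$ with $L\le t\le L^5$, and let $\|h-h_0\|_\ell\le H$. Proposition 4.2 gives

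$$
\big|\log Z(\mathbb T,h)-\mathfrak p|\mathbb T|\big|\le CL^{15}\delta\le\tfrac1{10}. \tag{5.2}
$$

**Lemma 5.1.** *Let $X$ be a set of at most $L$ blocks, and let $\mathbf u$ vanish on all other blocks. Remove the indicators of the blocks in $X$ from (3.3), and insert the factor $e^{(\mathbf u,\nabla\phi)}$. The resulting integral is at most*

$$
2Z(\mathbb T,h)\exp\Big(|X|(K+C\epsilon_0H^2)+\|\mathbf u\|_2^2+2\ell^{-3/2}\|h-h_0\|_\ell\|\mathbf u\|_1\Big).
$$

*Proof.* In Lemma 3.3, give the exponent $N/\ell$ to the layers containing a block of $X$. At least $M_i/2$ layers remain in direction $i$, and we give them the exponent $M_i/2$.

All exponents are at least $2r$. Hence, by (A1), a block outside $X$ contributes at most $e^{\mathfrak p+\delta}$. For $B\in X$ all three exponents equal $N/\ell$, so the relevant torus is $\Lambda_N$. Drop the mass term and apply (3.2). The contribution of $B$ is at most

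$$
\exp\Big(\ell^3f+\tfrac1{2\sigma_0}\|\sigma\nabla h+\mathbf u\|_B^2-\tfrac\sigma2\|\nabla h\|_B^2\Big).
$$

The claim follows from (A3), (5.2) and $|\sigma-\sigma_0|\le2\epsilon_0$. ∎

Let $\xi_*$ be the field $\xi$ for the scale ratio $L^5$, on the torus $\mathbb T_{L^5}$. This torus is a single large block, so the corresponding operator $A_*$ is translation invariant.

**Proposition 5.2.** *On the tori that define $\|V_+\|$, and for $\|h-h_{0,+}\|_{\ell_+}\le2H_+$,*

$$
V_+(h)=-\log\mathbb E\,e^{-\mathcal KV(h+\xi)}+O(\delta^{100}). \tag{5.3}
$$

*On $\mathbb T_{L^5}$, for $\|h-h_0\|_\ell\le1$ and every lattice vector $x$,*

$$
\log\mathbb E\,e^{-\mathcal KV(\tau_xh+\xi_*)}=\log\mathbb E\,e^{-\mathcal KV(h+\xi_*)}+O(\delta^{100}). \tag{5.4}
$$

*Proof.* Write $Z_{E'}$ for (3.3) with an event $E'$ in place of $E$. Convolution of Gaussians gives

$$
e^{-V_+(h)}=\mathbb E\,Z_{E_+}(h+\xi)/Z^0,
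$$

where $\xi$ is unconditioned. We make three changes, each with relative error $O(e^{-cK^2})$.

**Step 1: Restricting $\xi$.** On $E_+$ we have $|Q_B(\phi-h_0)|\le2K$ for every $B$. Given $\phi$, the field $\xi$ is Gaussian, with mean $A^{-1}Q^*DQ(\phi-h)$ and a covariance smaller than the original one. The mean has norm at most $CK$. If $C_1$ is large, we may therefore restrict to $\|\xi\|_\ell\le H/8$.

**Step 2: Replacing $E_+$ by $E_+\cap E$.** On $E_+\setminus E$ the set $Y$ of bad blocks is nonempty. It has at most eight elements in each new block, so $|Y|\le K^C$. Use the majorant (A2) on each block of $Y$, and apply Lemma 5.1 to $Y$ together with its neighbours. An edge lies in at most four blocks, which accounts for the factor 4 in (A2). The relative error is at most

$$
2\sum_{j\ge1}\big(|\mathbb T|\,e^{27(K+C\epsilon_0H^2)-c_1K^2}\big)^j\le e^{-cK^2},
$$

provided $\epsilon_0$ is small.

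**Step 3: Replacing $E_+\cap E$ by $E$.** Consider the normalized joint law of $(\xi,\phi)$ defined by $\mathbb E\,Z_E(h+\xi)$. By (5.2), the density of $\xi$ with respect to its Gaussian law is at most 2. Put $h'=h+\xi$ and $k=A^{-1}Q^*y$, where $\|y\|_2\le K$. Given $\xi$, the expectation of $e^{y\cdot Q(\phi-h')}$ equals

$$
e^{(k,Ak)/2}\,Z(h'+k)/Z(h')\le2e^{\|y\|_2^2/2}.
$$

Hence all the quantities $Q_B(\phi-h)$ and $Q_{B_+}(\phi-h)$ have size at most $K/4$, except with probability $e^{-cK^2}$. In that case $E_+$ holds. Now (5.3) follows from (4.2).

**Step 4: Translations.** Let $E_1$ be the event that all blocks are good and satisfy $|Q_B(\phi-h_0)|\le K$. Repeat the argument with $A_*$ and $E_1\cap\tau_xE_1$ in place of $A_+$ and $E_+$. Step 2 is not needed, because $E_1\subset E$.

In Step 3 we must also show that $\tau_xE_1$ is likely. We may assume $\|\xi_*\|_\ell\le cK$. A shifted block is bad with probability at most $e^{-cK^2}$, by (A2) and Lemma 5.1 with $|X|\le C$. The same lemma and Lemma 3.1(iii) bound the probability that its value of $Q$ differs by more than $K/2$ from that of an overlapping unshifted block.

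Finally, $A_*$ is translation invariant. Translating by $x$ maps the integral with data $(E_1\cap\tau_{-x}E_1,\,h)$ to the one with data $(E_1\cap\tau_xE_1,\,\tau_xh)$. This proves (5.4). ∎

### 5.2. The coupling constants

Suppose that $h_0=0$. The Taylor polynomial of degree six of $\mathcal U_V-\mathcal U_V(0)$ has the form

$$
P(s)=\ell^{-2}g_2|s|^2+\ell^{-1}g_4|s|^4+g_6|s|^6.
$$

Its Wick-ordered sum is $\mathcal I(P)(h)=\sum_x\mathbb E\,P(h_x+i\varphi_x)$. We also carry along a real number $z$, and define the remainder $R$ by

$$
V=\mathcal I(P)+\tfrac z2\|\nabla h\|_2^2+R. \tag{5.5}
$$

With $|g|=|g_2|+|g_4|+|g_6|$, we have $\|V\|\le K^C(|g|+|z|)+\|R\|$ and $v_\circ\le\|R\|$. By (4.6), the Taylor coefficients of $\mathcal U_R$ of degrees two to six are negligible. For $x=\ell^{1/2}|s|\le1$,

$$
\ell^3\big(\mathcal U_V(s)-\mathcal U_V(0)\big)=g_2x^2+g_4x^4+g_6x^6+O(\|R\|+\delta^{50}). \tag{5.6}
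$$

**Proposition 5.3.**

(i) *For any centres, $\|V_+\|\le L^{2.6}\delta$ and $\ell_+^3|\mathcal U_{V_+}(h_{0,+})-\mathcal U_V(h_{0,+})|\le\delta^{1.99}$.*

*In the remaining statements all centres are zero.*

(ii) *There is a linear rule for $z_+$ with the following property. Let $V,V'$ belong to admissible stages of two models with the same $\ell,\delta,\sigma,L,\delta_+$. The choice $V'=0$ is also allowed. Write $\partial$ for the difference of corresponding quantities, and put*

$$
\mathsf e=\delta^{-1/1000}\max(\|V\|,\|V'\|)\,\|\partial V\|+\delta^{40}.
$$

*Then*

$$
\begin{gathered}
|\partial g_{2,+}-L^2\partial g_2|+|\partial g_{4,+}-L\,\partial g_4|+|\partial g_{6,+}-\partial g_6|\le\mathsf e,\\
|\partial z_+-\partial z|\le K^C\|\partial R\|+\mathsf e,\qquad\|\partial R_+\|\le L^{-1/2}\|\partial R\|+\mathsf e.
\end{gathered} \tag{5.7}
$$

(iii) *If $|g_2|+|g_4|+|z|+\|R\|\le2\delta^{1.5}$, then $g_{6,+}=g_6-\beta g_6^2+O(\delta^{2.4})$, with $2\le\beta\le CK$.*

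(iv) *In case* (iii), *replacing $(\sigma,z_+)$ by $(\sigma+z_+,0)$ changes $g_+$ and $R_+$ by $O(\delta^{2.4})$.*

*Proof.* All estimates at the new scale hold on the ball of radius $2H_+$. By (5.3), up to a negligible error,

$$
V_+=\mathbb E\,\mathcal KV(\cdot+\xi)+\mathcal N(V),\qquad|\mathcal N(V)-\mathcal N(V')|\le L^{7}\max(\|V\|,\|V'\|)\|\partial V\|. \tag{5.8}
$$

The bound follows by differentiating $-\log\mathbb Ee^{-W}-\mathbb EW$ along a segment. It also holds on $\mathbb T_{L^5}$, with $L^{31}$ in place of $L^7$.

The first term in (5.8) has the local form required in (4.6) at scale $\ell_+$. Since $\varphi=\xi+\varphi_+$, its effective potential is $\mathcal U_V$. Together with Lemma 4.3, this proves the second claim of (i) and the first line of (5.7).

Replacing $h$ by $h_{0,+}$ changes each of the $K^CL^3$ terms of $\mathcal KV$ by at most $K^CL^{-1/2}\delta$. This completes the proof of (i).

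For the rest of (ii), note that the Gaussian average maps $\mathcal I(P)$ to $\mathcal I_+(P)$, and preserves $\|\nabla h\|_2^2$ up to a multiple of the volume. Put $U=U_{\partial R}$ and $w=K^C(\|\partial R\|+\delta^{100})$, where $C$ may increase from line to line. It suffices to prove that, modulo a multiple of the volume,

$$
\sum_b\mathbb E\,U(\tau_b(h+\xi))=\tfrac\zeta2\|\nabla h\|_2^2+O(w/L+\mathsf e/L), \tag{5.9}
$$

with $\zeta$ linear in $\partial R$ and $|\zeta|\le w$.

**Step 1: Reduction to polynomials.** Let $T=T_0+T_2+T_4+T_6$ be the Taylor polynomial of the even function $\bar U(k)=\mathbb EU(k+\varphi)$. Let $T^b$ be that of $\mathbb EU(k+\tau_b\xi)$. For $\|k\|_\ell\le K^CL^{-1/2}$, both Taylor remainders are $O(wL^{-4})$. Therefore

$$
\mathbb E\,T^b(k+\tau_b\varphi_+)=T(k)+O(wL^{-4}).
$$

Averaging over $k\mapsto k+i\tau_b\varphi_+$ inverts this Gaussian average on polynomials. Since the degree is bounded, it preserves the error bound. So the left side of (5.9) equals $\sum_b\mathbb E\,T(\tau_b(h+i\varphi_+))+O(w/L)$.

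**Step 2: Degrees four and six.** Up to negligible errors, $T_2$, $T_4$ and $T_6$ vanish on constant fields. By Lemma 3.1(ii), the argument of $T$ is the sum of three parts: a constant of size $L^{-1/2}$, a linear function of size $L^{-3/2}$, and a remainder of average size $L^{-5/2}$. These sizes hold up to factors $K^C$.

It follows that $T_6=O(wL^{-4})$. In $T_4$, the term with three constants and one linear function vanishes by reflection symmetry. All other terms are $O(wL^{-4})$ on average. The sum over cells is thus $O(w/L)$.

**Step 3: Degree two.** In $T_2$ the field $i\varphi_+$ contributes only a constant. We first show that $\sum_bT_2(\tau_bh)$ is nearly translation invariant.

Lift $h$ periodically to $\mathbb T_{L^5}$. By (5.4) and (5.8), $\mathbb E\,\mathcal K\partial V(h+\xi_*)$ is translation invariant up to $\mathsf e/L^2$. The averages of the first two terms of (5.5) are translation invariant up to negligible errors, so the same holds for $\partial R$.

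The kernels of $A_*^{-1}$ and $(-\sigma\Delta)^{-1}$ differ locally by $O(1/(L^5\ell))$. Consider the vectors $y$ in (3.1) for $\xi_*$ and $\varphi$, restricted to $K^C$ blocks. Their covariances are at least $\frac12$ and differ entrywise by $O(L^{-5})$, so their laws differ by at most $K^CL^{-5}$ in total variation. We may thus replace $\xi_*$ by $\varphi$ at a cost $wL^{-5}$ per cell.

Divide by the degree of the covering. Then $\sum_b\bar U(\tau_bh)$ is translation invariant up to $(w+C\mathsf e)/L^2$. By Lemma 4.3, so is its quadratic Taylor term, with an extra factor $K^C$.

We may now replace $\sum_bT_2(\tau_bh)$ by its average over translations, which is $(Jr\ell)^{-3}\sum_xT_2(\tau_xh)$. By $O(n)$ invariance, $T_2(k)=\sum_\alpha\mathfrak t(k^\alpha,k^\alpha)$ for a scalar symmetric form $\mathfrak t$, and $\mathfrak t(1,1)$ is negligible. Put $k_x=\tau_xh-h_x$. The identity $2\sum_xh_x\cdot k_x=-\sum_x|k_x|^2$ gives

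$$
\sum_xT_2(\tau_xh)=\sum_x\big(T_2(k_x)-\mathfrak t(1,|k_x|^2)\big).
$$

By Lemma 3.1, replacing $k_x$ by $k_x^{\rm lin}$ costs $O(wL^{-4})$ per term on average. By cubic symmetry, what remains is a multiple of $\|\nabla h\|_2^2$. This proves (5.9), and hence (ii).

**Step 4: Proof of (iii).** Up to $O(\delta^{2.45})$, we have $\mathcal N(V)=-\frac12g_6^2\operatorname{Var}_\xi\mathcal I(|s|^6)(h+\xi)$. This is a sum of covariances over pairs of sites. Pairs at distance greater than $r_+\ell_+$ are negligible. By (4.6) and Wick's theorem, its effective potential is

$$
-\tfrac12g_6^2\sum_{j=1}^6\frac{\big|\nabla_s^j|s|^6\big|^2}{j!}\operatorname{av}_x\sum_y\big(\mathsf C(x,y)^j-\mathsf C_+(x,y)^j\big).
$$

Only $j=3$ contributes to the coefficient of $|s|^6$.

We have $|\mathsf C|\le C/\ell$, $|\mathsf C_+|\le C/\ell_+$ and Lemma 3.2(i). The ranges $|x-y|\le\ell$ and $|x-y|\ge\ell_+$ therefore contribute $O(1)$ to the sum with $j=3$. In the range between them, the summand may be replaced by $(4\pi\sigma|x-y|)^{-3}$, with total error $O(1)$. Hence $\beta=c_n\sigma^{-3}\log L+O(1)$ with $c_n>0$.

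**Step 5: Proof of (iv).** Drop the subscript $+$, and note that $|z|\le K^C\delta^{1.5}$. Let $A'=A-z\Delta$ and

$$
\tilde h=A^{-1}A'h=h+\tfrac z\sigma(h-A^{-1}Q^*Qh).
$$

By (3.3), the new interaction is $V(\tilde h)-\frac z2(\nabla h,\nabla\tilde h)$, modulo a multiple of the volume and a negligible error. By Lemmas 3.2 and 4.3 it differs from $V(h)-\frac z2\|\nabla h\|_2^2$ by $O(\delta^{2.45})$. By (3.1), the two fields $\varphi$ can be coupled so that their difference has norm $O(K^C|z|)$. The resulting changes in $\mathcal U$ and $\mathcal I$ are of the same order. ∎

## 6. Consequences of the two-point assumption

The next two lemmas are versions of the principle that a free two-point function forces a free field [Poh69].

**Lemma 6.1.** *Let $\sigma_0=1$. For every small $\delta$ there is $\eta>0$ such that, under Assumption 2.1 and for large $N$, the stage with*

$$
\ell=\sigma=1,\qquad h_0=0,\qquad G=\{|\nabla_e\phi|\le H^2\text{ for all edges }e\}
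$$

*is admissible and satisfies $\|V\|\le\delta^{40}$.*

*Proof.* Condition (A2) follows from $1_{\{Y>a\}}\le e^{H(Y-a)}$. Suppose that the bound on $V$ fails for every $\eta$. Then there are models $\nu_j$ violating it, with $\eta_j\to0$, $N_j\to\infty$, and spatial mean of $\phi$ tending to zero in probability.

It suffices to show that, along a subsequence, multiples of $\rho_j$ converge vaguely to Lebesgue measure. Indeed, only finitely many tori are involved, and (3.3) is an integral over a compact set whose boundary has measure zero. For Lebesgue measure, $V$ is negligible.

Attach to each edge $\langle xy\rangle$ a variable $w=(\phi_x+\phi_y+\zeta)/2$, where the $\zeta$ are independent standard Gaussian vectors. The weight of the edge becomes $e^{-|\phi_x-w|^2-|w-\phi_y|^2}$. Given the variables $w$ on two opposite mid-edge planes, the two halves of the torus are independent and have mirror-image laws.

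Take the edge $\langle-e_1,0\rangle$ and put $Y=-\Delta\phi(0)-\zeta$. This is a function of $w$ and of the right half. Its mirror image is $Y'=-\Delta\phi(-e_1)-\zeta$. Assumption 2.1 with $M=N/2$ gives $\mathbb E\,\Delta\phi(0)\cdot\Delta\phi(-e_1)\to-n$, so $\mathbb E\,Y\cdot Y'\to0$.

Hence the conditional expectation of $Y$, given the left half and the variables $w$ on the two planes, tends to zero in $L^2$. Testing it against $e^{ia\cdot(2w-\phi_{-e_1})}=e^{ia\cdot(\phi_0+\zeta)}$ gives

$$
\mathbb E\big[(-\Delta\phi(0)-ia)\,e^{ia\cdot\phi_0}\big]\to0,\qquad a\in\mathbb R^n. \tag{6.1}
$$

Let $s=\phi_0$, and let $b$ be the sum of its neighbours. By (3.2) the pair $(s,b)$ is tight, and $6s-b$ has bounded second moments. The law of the pair is $e^{-3|s|^2+s\cdot b}$ times a product measure with first factor $\rho_j$. A subsequential limit has the same form, and its first factor $\rho$ is a vague limit of multiples of $\rho_j$.

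The limiting law of $s$ is $\mathsf m=\mathsf g\rho$, where $\mathsf g(s)=\int e^{-3|s|^2+s\cdot b}\varpi(db)$ and $\varpi$ is the second factor. By (6.1), $\nabla\mathsf m=-\mathbb E[6s-b\,|\,s]\,\mathsf m$ as distributions. So $\mathsf m$ is absolutely continuous, and then belongs to $W^{1,1}$.

Let $\mathcal C$ be the interior of the convex set $\{\mathsf g<\infty\}$. On $\mathcal C$ the equation reads $\nabla\mathsf m=\mathsf m\nabla\log\mathsf g$, so $\mathsf m=c\,\mathsf g1_{\mathcal C}$. The function $\mathsf g$ is locally bounded below, and a $W^{1,1}$ function has no jump across $\partial\mathcal C$. Therefore $\mathcal C=\mathbb R^n$, and $\rho$ is a multiple of Lebesgue measure. ∎

**Lemma 6.2.** *There is $C_3=C_3(n)$ such that for every integer $M$ there are $\eta>0$ and $\ell_*$ with the following property. Under Assumption 2.1 there is $\theta>0$ such that, for $\ell_*\le\ell\le\theta N$ and $|y|\le M$,*

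$$
\nu_N\big(|Q_B\phi-y|<1\text{ for all }B\subset[0,M\ell]^3\big)\ge e^{-C_3M^3}.
$$

*Proof.* For the massless free field on $\mathbb R^3$ and $y=0$, this follows from Šidák's inequality for symmetric rectangles [Šid67]. A shift by $y$ on the cube has Cameron–Martin cost $C|y|^2M\le CM^3$, so the bound holds for all $|y|\le M$.

Arguing by contradiction, it now suffices to consider models and scales with $\eta\to0$, $\ell\to\infty$ and $k_0\ell/N\to0$, whose rescaled zero mode tends to zero. We must show that the rescaled fields converge to the free field. We may take $\sigma_0=1$.

By (3.2) there is a subsequential limit $\Phi$. It is stationary and reflection positive, and it satisfies $\mathbb Ee^{\Phi(F)}\le e^{(F,(-\Delta)^{-1}F)/2}$. Assumption 2.1 and the infrared bound show that its covariance is $(-\Delta)^{-1}$.

Put $\Xi=(\partial_1+|\nabla_\perp|)\Phi$. This field determines $\Phi$ and has the covariance of white noise. It satisfies $\mathbb Ee^{\Xi(F)}\le e^{\|F\|_2^2/2}$.

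If $F$ is supported in $\{x_1>t\}$, then $\Xi(F)$ is uncorrelated with its reflection in $\{x_1=t\}$. The reason is that $\partial_1+|\nabla_\perp|$ annihilates decaying harmonic functions on that half-space. Reflection positivity then gives $\mathbb E[\Xi(F)\,|\,\Phi|_{\{x_1<t\}}]=0$. So, for $\|F\|_2=1$, the process $X_t=\Xi(F1_{\{x_1<t\}})$ is a martingale. It has a continuous version, because its increments are sub-Gaussian.

Split $X$ into $m$ increments $D_j$ of variance $1/m$. Average the inequality $\mathbb Ee^{\sum a_jD_j}\le e^{\sum a_j^2/(2m)}$ over independent Gaussian $a_j$ of variance $\epsilon m$. This gives

$$
\mathbb E\exp\Big(\tfrac{\epsilon m}2\sum_jD_j^2\Big)\le(1-\epsilon)^{-m/2}.
$$

Letting $m\to\infty$ and then $\epsilon\to0$ shows that $\langle X\rangle_\infty\le1$ almost surely. Its mean is one, so it equals one. The bounded martingale $e^{iaX_t+a^2\langle X\rangle_t/2}$ now shows that $\Xi(F)$ is standard Gaussian. ∎

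**Proposition 6.3.** *There are $\delta_*,\eta,\ell_*$, depending only on $n$, such that under Assumption 2.1 the following holds for some $\theta_*>0$. Consider an admissible stage with $h_0=0$, $\delta\le\delta_*^{0.9}$ and $\ell\le\theta_*\delta N$. For $|s|\le\ell^{-1/2}$ put $d=\ell^3(\mathcal U_V(s)-\mathcal U_V(0))$. Then:*

(i) $d\ge-\delta^{1.1}$.

(ii) *If also $\delta\ge\delta_*$ and $\ell\ge\ell_*$, then $d\le\delta^{1.1}$.*

*Proof.* Suppose that $|d|>\delta^{1.1}$. Run two flows from this stage, one with centre $0$ and one with centre $s$. Use the same scales $\ell_j=\lambda_j\ell$ for both, and the parameters $\delta_j=\lambda_j^{2.6}\delta$. Let $d_j$ be $\ell_j^3$ times the difference of their effective potentials, each evaluated at its own centre. Stop as soon as $|d_j|\ge C_4:=C_2+C_3+10$.

As long as $\lambda_j\le\delta^{-0.37}$, we have $\delta_j\le\delta^{0.03}$, which is small enough if $\delta_*$ is small. Proposition 5.3(i) preserves (A1). It also gives $d_j=(1+o(1))\lambda_j^3d$, since the relative error in one step is at most

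$$
C\delta_j^{1.99}/(\lambda_j^3\delta^{1.1})\le C\delta^{0.07}.
$$

So the procedure stops with $\lambda_j\le\delta^{-0.37}$. The values of $\mathfrak p$ for the two flows satisfy

$$
|\mathfrak p^s-\mathfrak p^0+d_j|\le1.
$$

By (3.4), condition (A3) therefore holds for both flows until we stop. We now work at the final scale.

If $d<0$, then $\mathfrak p^s\ge\ell_j^3f+2$. But $Z(\Lambda_N,h)\le\mathcal Z_N$ for every constant field $h$. This contradicts (4.3), and proves (i).

If $d>0$, the same inequality gives $\mathfrak p^0\le\ell_j^3f+1$, and hence $\mathfrak p^s\le\ell_j^3f+2-C_4$. In each block use

$$
1_{\{|Q_B(\phi-s)|<1\}}\le e^{1/2}\,1_{G_B}1_{\{|Q_B(\phi-s)|\le H_j^2\}}e^{-|Q_B(\phi-s)|^2/2}+1_{G_B^c}.
$$

By Lemma 3.3, (3.2) and (A2), the event in Lemma 6.2 with $y=\ell_j^{1/2}s$ has probability at most

$$
\big(e^{3-C_4}+e^{-c_1K_j^2}\big)^{M^3}<e^{-C_3M^3}.
$$

Choose $M\ge\delta_*^{-1/2}\ge|y|$, and take $\eta$ and $\ell_*$ from Lemma 6.2. This is a contradiction, which proves (ii). ∎

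## 7. Classification of the limits

Choose $\delta_0\le\delta_*^2$ sufficiently small. Then choose $\eta_n$ so that Proposition 6.3 holds, and Lemma 6.1 holds with $\delta=\delta_0$. From now on all centres are zero. We write

$$
\theta=\ell/N,\qquad\gamma=|g_2|+|g_4|,\qquad w=|g_6|+|z|+\|R\|.
$$

### 7.1. The quadratic and quartic couplings

**Lemma 7.1.** *There is $C_5$, depending on the sequence $(\nu_N)$, such that every admissible stage with $\delta\le\delta_0$ and $\gamma+w\le\delta^{1.005}$ satisfies*

$$
\gamma\le\max(\delta^{1.9},C_5\theta).
$$

*Proof.* Suppose not. Continue the flow with $\sigma$ fixed and

$$
\delta_{j+1}=\max\big(\delta_j,\,(L^2|g_2|+L|g_4|)^{0.95}\big),
$$

where the couplings are those of stage $j$. Apply (5.7) with $V'=0$ and $\mathsf e\le\delta_j^{1.99}$. By induction,

$$
\delta_j^{1.9}\le\gamma_j\le\delta_j^{1.005},\qquad\gamma_j\ge\tfrac12\gamma\,\ell_j/\ell,\qquad w_j\le K^C\delta^{1.005}+\delta_j^{1.9}.
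$$

Here we use that $\gamma_{j+1}\ge L\gamma_j(1-\gamma_j^{0.04})$, and that $\delta_j$ stays equal to $\delta$ for only boundedly many steps. With $C_5=2/\min(\theta_0,\theta_*)$, all these stages are admissible and satisfy $\ell_j\le\theta_*\delta_jN$.

Stop when $\delta_j\ge\delta_*$ for the first time. If $\delta_0$ is small, this takes so many steps that $\ell_j\ge\ell_*$. At that stage $\gamma_j\ge\delta_j^{1.06}$ and $w_j\le\delta_j^{1.5}$. By (5.6), some $s$ has $|d|\ge c\gamma_j>\delta_j^{1.1}$. This contradicts Proposition 6.3. ∎

### 7.2. Decay of the sextic coupling

Start from the stage of Lemma 6.1, with $z=0$. After each step, absorb $z$ into $\sigma$ by Proposition 5.3(iv). Until $\theta\ge\delta^2$ for the first time, we claim that we can maintain

$$
z=0,\qquad|g_6|\le\delta^{1.01},\qquad\gamma\le\delta^{1.5},\qquad\|R\|\le\delta^{1.5}, \tag{7.1}
$$

while replacing $\delta$ by $\delta^{1.01}$ at least once every $\delta^{-1.1}$ steps.

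On this schedule, each value of $\delta$ is used only at scales $\ell$ bounded independently of $N$. Moreover, $\theta\le\delta^{1.9}$ throughout. So $\theta\to0$ uniformly as $N\to\infty$. For large $N$ we therefore have $C_5\theta\le\delta^{1.5}$ and $\theta\le\theta_*\delta$.

We now check the claim at a fixed $\delta$.

- Lemma 7.1 preserves the bound on $\gamma$.
- By (5.7), the bound on $R$ is preserved, and $\|R\|\le\delta^{1.9}$ after boundedly many steps.
- Proposition 6.3(i) and (5.6) give $g_6\ge-\delta^{1.05}$.
- If $g_6\ge\delta^{1.05}$, then Proposition 5.3(iii) and (iv) give $g_{6,+}\le g_6-\delta^{2.1}$. Otherwise $g_{6,+}\le2\delta^{1.05}$.

Hence, in fewer than $\delta^{-1.1}$ steps, we reach $|g_6|\le2\delta^{1.05}$ and $\|R\|\le\delta^{1.9}$. One more step gives (7.1) with $\delta^{1.01}$ in place of $\delta$.

The change of $\sigma$ is at most $\delta^{1.4}$ per step, hence at most $\delta^{0.3}$ for each value of $\delta$. The total is less than $\epsilon_0$ if $\delta_0$ is small. This proves the claim.

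When $\theta\ge\delta^2$ for the first time, the parameter has a value $\bar\delta_N$, and $\bar\delta_N\to0$. From then on we keep $\sigma=\sigma_N$ fixed and take $\delta=\max(\bar\delta_N,\theta^{0.95})$. By (5.7) and Lemma 7.1,

$$
w\le\bar\delta_N^{1.006}+\delta^{1.9},\qquad\gamma\le\max(\delta^{1.9},C_5\theta). \tag{7.2}
$$

The flow thus remains admissible up to a positive value of $\theta$ that is independent of $N$.

### 7.3. Proof of Theorem 2.2

Pass to a subsequence along which $\sigma_N\to\sigma_\infty$ and $\log_2N$ is constant modulo $\log_2J$. Fix a small $\theta_1$ such that $\theta_1N$ is a power of $J$. Define $\theta_{j+1}$ by requiring $\theta_j/\theta_{j+1}$ to be the power of $J$ closest to $\theta_j^{-2\kappa}$.

The allowed range of $L$ lets the flow enter this sequence of scales and then follow it. For each fixed $j$, the flow visits $\theta_j$, with $\delta=\theta_j^{0.95}$, once $N$ is large. Below, $\theta$ belongs to this sequence. We first let $N\to\infty$, along a further subsequence on which all couplings converge, and then let $\theta\to0$. Constants may now depend on the models.

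**Step 1: Asymptotic couplings.** Consider two such flows, or one flow and $V'=0$. Suppose that $\mathsf e=O(\theta^a)$ in (5.7), with $1<a<4$ and $a\ne2$. By (7.2), $\partial g_6$, $\partial z$ and $\partial R$ tend to zero as $\theta\to0$. The increments of $\partial g_4/\theta$ and $\partial g_2/\theta^2$ are $O(\theta^{a-1})$ and $O(\theta^{a-2})$. Summing (5.7) therefore gives constants $\alpha_4,\alpha_2$ such that

$$
|\partial g_2-\alpha_2\theta^2|+|\partial g_4-\alpha_4\theta|+|\partial g_6|+|\partial z|+\|\partial R\|=O(\theta^{a-0.01}). \tag{7.3}
$$

If $a<2$, the term $\alpha_2\theta^2$ can be omitted.

For $V'=0$, the bound $\|V\|\le\theta^{0.95}$ allows $a=1.89$. Hence $g_4=\alpha\theta+O(\theta^{1.88})$ for some $\alpha$, and the other coordinates are $O(\theta^{1.88})$. Proposition 6.3(i) and (5.6) give $\alpha\theta\ge-2\theta^{1.045}$, so $\alpha\ge0$.

**Step 2: The reference flows.** Multiply the field of $\nu_N^{g,m}$ by $\sigma_N^{-1/2}$. This gives a model with $\sigma_0=\sigma_N$. Start its flow at $\ell=1$, with $\sigma=\sigma_N$, $\delta=N^{-0.95}$, $z=0$ and the event $G$ of Lemma 6.1.

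Let $P_N$ be its on-site potential, whose coefficients are $O(1/N)$. At $\ell=1$, $e^{-V(h)}$ is the Gaussian average of $1_E\exp(-\sum_xP_N(\phi_x))$, with mean $h$ and covariance $A^{-1}$. Expanding the exponential gives

$$
g_4=\sigma_N^2g/N+O(N^{-1.9}),\qquad g_2=O(1/N),\qquad w=O(N^{-1.9}).
$$

For two masses $m$ and $m'$, it gives

$$
\partial V=\sigma_N(m-m')N^{-2}\|h\|_2^2+O(N^{-2.9}).
$$

The model is tight and satisfies Assumption 2.1 for every $\eta$, so Lemma 7.1 applies to it. Its flow can therefore be continued with $\delta=\theta^{0.95}$ through the scales $\theta_j$.

Sum (5.7) forwards from $\theta=1/N$. This shows that the constant $\alpha$ of the reference flow is $\sigma_\infty^2g$. For two masses, the same summation propagates the bound $\|\partial V\|\le\theta^{1.9}$, so that $\mathsf e=O(\theta^{2.8})$. It gives

$$
\alpha_4=0,\qquad\alpha_2=\sigma_\infty(m-m'). \tag{7.4}
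$$

**Step 3: Matching.** Suppose that $\alpha>0$. Compare our flow with the reference flow for $g=\alpha/\sigma_\infty^2$. Then $\|\partial V\|\le\theta^{1.87}$, so (7.3) holds with $a=2.8$ and $\alpha_4=0$. By (7.4), we can choose $m\in\mathbb R$ so that $\alpha_2=0$. Then $\|\partial V\|\le\theta^{2.78}$, and (7.3) with $a=3.7$ gives

$$
\|V-V'\|\le\theta^{3.6}. \tag{7.5}
$$

If $\alpha=0$, then $\|V\|\le\theta^{1.87}$. Now (7.3), with $V'=0$ and $a=3.7$, gives

$$
\big\|V-\alpha_2N^{-2}\|h\|_2^2\big\|\le\theta^{3.65}. \tag{7.6}
$$

If $\alpha_2>0$, the reference flow with $g=0$ and $m=\alpha_2/\sigma_\infty$ satisfies the same estimate, so (7.5) holds again. The case $\alpha_2\le0$ is excluded in Step 5.

**Step 4: The whole torus.** The torus $\Lambda_N$ has $1/\theta$ blocks per side, and $v_\circ\le\|R\|\le\theta^{1.8}$. So Proposition 4.2 applies to it. Summing (7.5) over its cells gives

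$$
V(\Lambda_N,h)-V'(\Lambda_N,h)=\text{const}+O(\theta^{0.6}),\qquad\|h\|_\ell\le H. \tag{7.7}
$$

Let $y_B=Q_B\phi+\zeta_B$, where the $\zeta_B$ are independent standard Gaussian vectors. By (3.2), (A2) and the tightness of $\hat u(0)$, the event $E\cap\{\max_B|y_B|\le K/2\}$ has probability $1-o(1)$ in both models. By (3.3), the density of $y$ on the event $E$ is proportional to

$$
\exp\big(-V(\Lambda_N,h)+\tfrac12(h,Ah)-\tfrac12\|y\|_2^2\big),\qquad h=A^{-1}Q^*y. \tag{7.8}
$$

If $\max_B|y_B|\le K$, then $\|h\|_\ell\le H$. So (7.7) shows that the two laws of $y$ are $o(1)$ apart in total variation.

Let $x_B$ be the centre of $B$. For each fixed $k$, (3.2) shows that

$$
\hat u(k)-\theta^{5/2}\sum_By_B\,e^{-2\pi ik\cdot x_B/N}
$$

has mean square $O(\theta^2)$. Hence $\nu$ has the same Fourier marginals as $\sigma_\infty^{-1/2}\Phi$, where the law of $\Phi$ is a limit point of $\nu_N^{g,m}$.

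**Step 5: Conclusion.** Suppose that (7.6) holds with $\alpha_2\le0$. Put $\bar y=\theta^{5/2}\sum_By_B$, and choose $T$ so that $|\bar y|\le T$ has probability greater than $2/3$.

Add the same vector to all $y_B$, so that $\bar y$ moves by a distance $3T$. This leaves $(h,Ah)-\|y\|_2^2$ unchanged. Up to $o(1)$, it changes $V$ only through the term $\alpha_2|\bar y|^2$, which does not increase. By (7.8), the translated event has probability at least $2/3-o(1)$. It is disjoint from the original event, which is impossible.

We have shown that $\nu$ is the law of $\sqrt{Z_\infty}\,\Phi$, with $Z_\infty=1/\sigma_\infty$. By (3.2), the second moments of the nonzero Fourier modes converge. For $\Phi$, the averages in Assumption 2.1 tend to one as $M\to\infty$. Therefore $1-\eta\le Z_\infty\le1$. ∎

## 8. Limits of quantum Gibbs states

*Proof of Theorem 2.3.* We compare $\Gamma$ with a classical measure through coherent states; see [LNR15, Lia26b] for related arguments.

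Let $\mathsf h^\downarrow$ and $\mathsf h^\uparrow$ be the lower and upper symbols of $\mathbb H$. Each equals $\frac12\|\nabla\phi\|_2^2$ plus a radial on-site polynomial, and

$$
|\mathsf h^\uparrow-\mathsf h^\downarrow|\le C\lambda N^a\sum_x(1+|\phi_x|^{2p-2}).
$$

Let $\nu_N\propto e^{-\mathsf h^\uparrow}$. This measure has the form (2.1). The identity $\mathbb E_{\nu_N}[\phi\cdot\nabla_\phi\mathsf h^\uparrow]=2N^3$ and Young's inequality give $\mathbb E_{\nu_N}|\phi_x|^{2p}\le N^C$. In this proof, constants depend on $p$ and $a$.

Let $Z^\downarrow$ and $Z^\uparrow$ be the classical partition functions of the two symbols, with the coherent-state normalization. The Berezin–Lieb inequalities [Ber72, Lie73] give $\operatorname{Tr}e^{-\mathbb H}\ge Z^\downarrow$. They also bound the von Neumann entropy of $\Gamma$ above by the classical entropy of $\mu_N$. Since $\operatorname{Tr}(\mathbb H\Gamma)=\int\mathsf h^\uparrow d\mu_N$, the relative entropy satisfies

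$$
\mathcal H(\mu_N,\nu_N)\le\log\frac{Z^\uparrow}{\operatorname{Tr}e^{-\mathbb H}}\le\log\frac{Z^\uparrow}{Z^\downarrow}\le\mathbb E_{\nu_N}|\mathsf h^\downarrow-\mathsf h^\uparrow|\le\lambda N^C.
$$

This tends to zero if $C(p,a)$ is large. By Pinsker's inequality, $\mu_N$ and $\nu_N$ have the same limits.

Let $X$ be the real or imaginary part of a component of $\omega_N(k)^{1/2}\hat u(k)$, with $k\ne0$. By (3.2) and the entropy inequality, for small $t>0$,

$$
\mathbb E_{\mu_N}X^2\le\mathbb E_{\nu_N}X^2+Ct+t^{-1}\mathcal H(\mu_N,\nu_N),
$$

uniformly in $k$. Moreover,

$$
\tfrac12\omega_N(k)\,\mathbb E_{\mu_N}|\hat u(k)|^2=\lambda N^{-2}\omega_N(k)\big(\operatorname{Tr}(\hat a_k^*\hat a_k\Gamma)+1\big).
$$

So $\nu_N$ satisfies Assumption 2.1 with $\eta=\eta_2$ for large $N$, and Theorem 2.2 applies. ∎

## Appendix A. Lattice estimates

*Proof of Lemma 3.1.* (i) The quantity $[\cdot]_B$ is invariant under reflections. It is submultiplicative, because an intersection of boxes is a box. A translated block is covered by eight blocks, which gives the bound on $\tau_xh$. Summing the gradient along the three coordinate directions in turn gives

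$$
[h]_B\le\max_B|h|+\ell\sum_i[\nabla_ih]_B.
$$

The product bound follows from the discrete Leibniz rule.

(ii) Near a block of side $L\ell$, write $\nabla_ih=\sum_ja_j1_{Y_j}$ with $\sum_j|a_j|\le C(L\ell)^{-3/2}$. This gives the first two bounds. A box $Y_j$ contributes to $k_x-k_x^{\rm lin}$ only if its boundary meets $x+X$. That happens for a fraction at most $Ca/L$ of the points $x$.

(iii) Join $B$ to $X$ by nested cubes of sides $a_j=2^j\ell$. By the Poincaré inequality and duality, the difference of two consecutive averages equals $(\mathbf v_j,\nabla\phi)$. Here $\mathbf v_j$ is supported in the larger cube and $\|\mathbf v_j\|_2\le Ca_j^{-1/2}$, so $\|\mathbf v_j\|_1\le Ca_j$. Sum over $j$. ∎

*Proof of Lemma 3.2.* (i) The Poincaré inequality on blocks gives $A\ge c\ell^{-2}$. Conjugating by an exponential weight of slope $c/\ell$ gives

$$
\|1_BA^{-1}1_{B'}\|\le C\ell^2e^{-c\operatorname{dist}(B,B')/\ell}.
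$$

Put $G_\ell=(-\sigma\Delta+\ell^{-2})^{-1}$ and $W=\ell^{-2}-Q^*Q$. Then

$$
A^{-1}=G_\ell+G_\ell WG_\ell+G_\ell WA^{-1}WG_\ell.
$$

The kernel of $G_\ell$ satisfies (i), so $\|1_BG_\ell\delta_x\|_2\le C\ell^{1/2}e^{-c\operatorname{dist}(x,B)/\ell}$. The last two terms are therefore bounded by $C\ell^{-1}e^{-c|x-y|/\ell}$.

(ii) Part (i) bounds $h=A^{-1}Q^*y$ pointwise, and $-\sigma\Delta h=Q^*(y-Qh)$. Near $B$, write $h$ as the lattice Newton potential of the nearby sources plus a harmonic function.

Each weight $\chi_{B'}$ is an average of indicators of boxes. The gradient of the Newton kernel has $\ell^1$ norm $O(\ell)$ on a ball of radius $C\ell$. These two facts bound the norm of the potential. The harmonic part is handled by interior derivative estimates and

$$
[g]_B\le\sum_{S\subset\{1,2,3\}}\ell^{|S|}\max_B|\nabla_Sg|,
$$

where $\nabla_S=\prod_{i\in S}\nabla_i$.

(iii) Interpolate linearly between $G_\ell^{-1}$ and $A$. The interpolating operators $A_t$ satisfy (i), and $\partial_t\log\det A_t=-\operatorname{Tr}(A_t^{-1}W)$. By the method of images, this trace per block differs from its value on $\mathbb Z^3$ by $O(e^{-c\min M_i})$. The heat-kernel representation gives the same estimate for $\log\det G_\ell^{-1}$. ∎
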